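\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\p}{\mathfrak p}
\newcommand{\bv}{\bar v}
\newcommand{\bw}{\bar w}
\newcommand{\isom}{\overset{\sim}{\rightarrow}}
\newcommand{\dsup}{\delta_{\mathrm{sup}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
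\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{The Neukirch--Uchida theorem for arbitrary\\ sets of primes of nonzero density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a set $S$ of primes of a number field $K$, let $G_{K,S}$ be the Galois group of the maximal extension of $K$ unramified outside $S$. We show that every isomorphism $G_{K_1,S_1}\isom G_{K_2,S_2}$ comes from a unique isomorphism of fields, provided that one of $S_1$, $S_2$ has positive upper Dirichlet density. Nothing is assumed about the other set, and no prime number has to be invertible on either side. The proof also covers the maximal prosolvable quotients and many sets of density zero, including arbitrarily sparse ones.
\end{abstract}

\tableofcontents

\section{Introduction}
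Given a number field $K$ and a set $S$ of its primes, let $K_S$ be the maximal extension of $K$ unramified outside $S$, and put $G_{K,S}=\operatorname{Gal}(K_S/K)$. When $S$ contains every prime, the theorem of Neukirch and Uchida (\cite{Neukirch}, \cite{Uchida}) says that isomorphisms between such groups come from isomorphisms of fields. It is natural to ask for which smaller sets this remains true (cf.\ \cite{NSW}, (12.3.4) Question). We prove the following.

\begin{mainthm}
Let $S_1$ and $S_2$ be arbitrary sets of primes of number fields $K_1$ and $K_2$. Assume that, for at least one $i$, the set of prime numbers lying below $S_i$ has positive upper Dirichlet density. Then every isomorphism $G_{K_1,S_1}\isom G_{K_2,S_2}$ is induced by a unique isomorphism $\tau:K_{2,S_2}\isom K_{1,S_1}$ with $\tau(K_2)=K_1$.
\end{mainthm}

The assumption holds whenever $S_i$ itself has positive upper density.

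The closest earlier results are those of Ivanov and Shimizu. Ivanov \cite{Ivanov1} proved that $K_1\simeq K_2$ when both sets are stable, $K_1$ is totally imaginary and Galois over $\bQ$, and some further conditions hold. Shimizu \cite{Shimizu1} replaced stability by density conditions. His theorems require each $S_i$ to contain the archimedean primes and all primes above two prime numbers. They also require a condition $(\star_l)$ on the second set, and either a large density or a part of nonzero density which is defined over a totally real subfield. In \cite{Shimizu2} he obtained the isomorphism $\tau$. There the prime numbers which are invertible in the ring of $S_1$-integers and split completely in $L$ must have nonzero density for every finite Galois subextension $L$ of $K_{1,S_1}/K_1$. The theorem above contains these results. Related recent work includes a reconstruction algorithm for certain sets of density one \cite{MW}, a variant for maximal tamely ramified extensions \cite{KS}, and a treatment of open homomorphisms for solvably closed extensions \cite{OpenAI}.

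Shimizu's method rests on the $l$-adic cyclotomic character and on $\bZ_l$-extensions. In our situation $K_S$ need not contain any cyclotomic $\bZ_l$-extension, and we use tamely ramified characters instead.

In \S\ref{s:measure}, we introduce the hypothesis that is actually used: the limit points in $G_\bQ$ of the Frobenius elements of $S$ form a set of positive Haar measure. It is weaker than nonzero density, and it is inherited by finite extensions of $K$. Haar measure was applied to Frobenius elements in multiple $\bZ_l$-extensions in \cite{Shimizu1}, and densities that take account of primes of higher degree were introduced in \cite{Ivanov3}.

In \S\ref{s:GW}, we show that Grunwald--Wang problems of prime exponent, with ramification restricted to $S$, become solvable over a suitable finite extension (Theorem \ref{GW}). The idea of killing the obstruction in a tower comes from the theory of stable sets \cite{Ivanov2}, where the obstruction groups have bounded order. We have no such bound. We combine Steinhaus's observation on translates of sets of positive measure with a differencing argument of the kind familiar from additive combinatorics.

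In \S\ref{s:local}, we deduce the local correspondence by Neukirch's Brauer group method \cite{Neukirch}, assuming that both sets satisfy the hypothesis. In \S\ref{s:oneside}, an index computation shows that if one set satisfies it, then so does the other (Theorem \ref{oneside}).

In \S\ref{s:fields}, we construct $\tau$. Each pair of corresponding primes gives a set of embeddings into $\Qbar$, and we call the sets that arise infinitely often lines. Quadratic characters force certain intersections of lines to have even cardinality. It follows that the lines through the inclusion of $K_{1,S_1}$ have exactly one other common point, and that point is $\tau$. The main results are collected in \S\ref{s:main}.

\section*{Notations}
\begin{itemize}[leftmargin=*]
\item Algebraic extensions of $\bQ$ are subfields of a fixed algebraic closure $\Qbar$. We write $G(F'/F)$ for a Galois group and $G_F$ for an absolute Galois group. Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological.

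\item Primes may be archimedean, and a complex prime above a real one is regarded as ramified. The set of primes of $F$ above $S$ is denoted by $S(F)$, or just $S$. We write $\ch(S)$ for the set of residue characteristics of the nonarchimedean primes in $S$, and $S^\circ$ for the set of nonarchimedean primes in $S$ of odd residue characteristic. The upper Dirichlet density is denoted by $\dsup$. ``Almost all'' means ``all but finitely many''.

\item We write $F_v$ for the union of the completions at $v$ of the number fields in $F$, and $D_v$, $I_v$ for decomposition and inertia groups. A \emph{Frobenius lift} at a prime $u\mid p$ of $\Qbar$ is an element of $D_u\subset G_\bQ$ inducing $x\mapsto x^p$ on the residue field. We freely use class field theory and the standard facts on local Galois groups in \cite{NSW}, Chapter VII. In particular, the absolute Galois group of a $p$-adic field is finitely generated, prosolvable and torsion free.

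\item An extension $\Omega/K$ is \emph{$S$-closed} if it is a Galois subextension of $K_S/K$ and $\Omega$ has no nontrivial abelian extension inside $K_S$. Examples are $K_S/K$ and its maximal prosolvable subextension. If $L/K$ is a finite subextension, then $\Omega/L$ is $S(L)$-closed and contains every abelian extension of $L$ unramified outside $S$.

\item For $F\subset\Qbar$, let $X_F$ be the set of embeddings $F\to\Qbar$, with its left action of $G_\bQ$. Let $o\in X_F$ be the inclusion, and put $O_F(g)=\{g^jo\mid j\in\bZ\}$ for $g\in G_\bQ$. For a prime $u$ of $\Qbar$ and $y\in X_F$, we write $y^{-1}u$ for the prime of $F$ obtained by pulling back. The fibres of $y\mapsto y^{-1}u$ are the $D_u$-orbits.

\item Let $H\subset G_\bQ$ be a finitely generated subgroup. An extension $M/L$ of a number field $L$ is \emph{$H$-split} if $G_L\cap\gamma H\gamma^{-1}\subset G_M$ for all $\gamma\in G_\bQ$. This property is preserved by towers, composita and base change. If $H\supset D_u$, it implies that the primes of $L$ above $u|_\bQ$ split completely in $M$. The groups $G_L\cap\gamma H\gamma^{-1}$ are finitely generated and fall into finitely many $G_L$-conjugacy classes. So, for a prime number $m$, the characters defining $H$-split extensions form a subspace of finite codimension in $H^1(G_L,\bF_m)$.

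\item We write $\lambda$ for the Haar measure on $G_\bQ$ of total mass $1$. For a closed subset $A\subset G_\bQ$, let $A^*$ be the set of $g\in A$ all of whose open neighbourhoods meet $A$ in a set of positive measure. Then $\lambda(A\setminus A^*)=0$.
\end{itemize}

\section{The Frobenius measure and separated pairs}\label{s:measure}
In this section, we define our hypothesis on $S$ and construct some auxiliary extensions unramified outside $S$.

\begin{definition}
Let $S$ be a set of primes of a number field $K$. Let $C(S)$ be the set of $g\in G_\bQ$ such that every neighbourhood of $g$ contains Frobenius lifts at primes $u\in S(\Qbar)$ of arbitrarily large residue characteristic. This set is closed. The \emph{Frobenius measure} of $S$ is $\lambda(S)=\lambda(C(\ch(S)))$.
\end{definition}

Neither $C(S)$ nor $\lambda(S)$ changes when $S$ is replaced by $S(L)$ for a finite extension $L/K$.

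\begin{lem}\label{density}
We have $\lambda(S)>0$ if and only if $\lambda(C(S))>0$. Moreover,
\[\lambda(S)\geq\dsup(\ch(S))\geq\dsup(S)/[K:\bQ].\]
\end{lem}
\begin{proof}
The set $C(S)$ is stable under conjugation by $G_K$, and $C=C(\ch(S))$ is the union of its finitely many $G_\bQ$-conjugates. This gives the first assertion. Let $V$ be an open normal subgroup of $G_\bQ$. By compactness, the Frobenius lifts above almost all $p\in\ch(S)$ lie in $CV$. So $\dsup(\ch(S))\leq\lambda(CV)$ by the Chebotarev density theorem, and $\inf_V\lambda(CV)=\lambda(C)$. Finally, at most $[K:\bQ]$ primes of $K$ lie above a given prime number.
\end{proof}

Let $L$ be a number field and $M/L$ an abelian extension, possibly infinite, with Galois group $E$ written additively. The rule $y+z=y\circ z$ defines an action of $E$ on $X_M$. It commutes with $G_\bQ$ and is simply transitive on the fibres of $X_M\to X_L$. Let $V$ be an open normal subgroup of $G_\bQ$ acting trivially on $X_L$. Then $n\in V$ acts on the fibre over $y\in X_L$ as translation by an element $t_y(n)\in E$. Each $t_y:V\to E$ is a homomorphism, and $t_y(\gamma^{-1}n\gamma)=t_{\gamma y}(n)$ for $\gamma\in G_\bQ$. For $g\in G_\bQ$ and $j\geq0$ we put
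\[\psi_{g,j}=\sum_{i=0}^{j-1}t_{g^io}:V\to E.\]
This homomorphism depends only on $gV$ and $j$, and
\begin{equation}\label{power}
(gn)^jy=g^jy+\psi_{g,j}(n)\qquad(n\in V,\ y\in X_M\text{ above }o\in X_L).
\end{equation}
If $mE=0$ and $e=\#O_L(g)$, then $g^e$ acts on the fibre over $o$ as a translation. So $g^{em}$ fixes this fibre pointwise.

\begin{definition}
Two elements $g,h\in G_\bQ$ are \emph{separated in $L$} if $O_L(g)\cap O_L(h)=\{o\}$.
\end{definition}

\begin{lem}\label{characters}
Let $m$ be a prime number, and $\Sigma$ an infinite set of nonarchimedean primes of a number field $L$ whose norms are congruent to $1$ modulo $m$. Then every subspace of finite codimension in $H^1(G_{L,\Sigma},\bF_m)$ contains characters ramified at primes of arbitrarily large residue characteristic.
\end{lem}
\begin{proof}
The ray class group modulo a product of $k$ distinct primes of $\Sigma$ has $m$-rank at least $k-\dim\mathcal O_L^\times/\mathcal O_L^{\times m}$. So the subspace is infinite. On the other hand, only finitely many characters of order $m$ are unramified outside a given finite set.
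\end{proof}

\begin{lem}\label{supply}
Let $S$ be a set of primes of a number field $L$, $m$ a prime number, and $H\subset G_\bQ$ a finitely generated subgroup. Let $h\in C(S)$, and assume that $m-1$ divides $\#O_L(h)$. Then there is an $H$-split elementary abelian $m$-extension $L^\sharp/L$, unramified outside $S$, with the following property. For every $V$ as above, $g\in G_\bQ$ and $j\geq1$, the group $\psi_{g,j}(V)\subset G(L^\sharp/L)$ is infinite if one of the following holds:
\begin{itemize}
\item[(a)] Some translate $\gamma O_L(h)$, with $\gamma\in G_\bQ$, contains exactly one of the points $o$ and $g^jo$.
\item[(b)] $g$ and $h$ are separated in $L$, and $m\cdot\#O_L(g)$ does not divide $j$.
\end{itemize}
\end{lem}
\begin{proof}
Choose $u_1,u_2,\ldots\in S(\Qbar)$ with distinct residue characteristics $p_s\neq m$, unramified in $L$, whose Frobenius lifts act on $X_L$ as $h$ does. Then $y^{-1}u_s=u_s|_L$ if and only if $y\in O_L(h)$. The norm of $u_s|_L$ is $p_s^{\#O_L(h)}\equiv1\pmod m$. Let $L^\sharp$ be the maximal $H$-split elementary abelian $m$-extension of $L$ unramified outside $\{u_s|_L\}_s$.

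Suppose that $\psi_{g,j}(V)$ is finite. Then $\psi_{g,j}$ vanishes on an open normal subgroup $V'\subset V$ of $G_\bQ$. By Lemma \ref{characters}, there is an $s$ such that $I_{u_s}\subset V'$ and $u_s|_L$ ramifies in $L^\sharp$. Let $n\in I_{u_s}$ generate the maximal pro-$m$ quotient of $I_{u_s}$. Then $t_y(n)$ generates the inertia group of $y^{-1}u_s$ in $G(L^\sharp/L)$. No prime above $p_s$ other than $u_s|_L$ ramifies in $L^\sharp$. Hence $t_y(n)\neq0$ if and only if $y\in O_L(h)$.

For every $n'\in V'$ we have
\[0=\psi_{g,j}(g^{-1}n'g)-\psi_{g,j}(n')=t_{g^jo}(n')-t_o(n').\]
Taking $n'=\gamma n\gamma^{-1}$ shows that (a) fails. In particular, $g^jo\in O_L(h)$. If $g$ and $h$ are separated, then $e=\#O_L(g)$ divides $j$, and $0=\psi_{g,j}(n)=(j/e)\,t_o(n)$. So (b) fails as well.
\end{proof}

\begin{prop}\label{separate}
Let $\Omega/K$ be $S$-closed, and $A\subset C(S)$ a closed subset with $\lambda(A)>0$. Let $L_0/K$ be a finite subextension of $\Omega/K$, $H\subset G_\bQ$ a finitely generated subgroup, and $N$ a positive integer. Then there are a finite $H$-split extension $L/L_0$ in $\Omega$ and elements $g,h\in A^*$, separated in $L$, such that $N$ divides $\#O_L(g)$ and $\#O_L(h)$.
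\end{prop}
\begin{proof}
We begin with an observation.
\begin{itemize}
\item[$(*)$] In the situation of Lemma \ref{supply}, let $g\in A^*$. Then there are $g'\in A^*\cap gV$ and a finite subextension $M$ of $L^\sharp/L$ such that $g'^jo\notin O_M(h)$ for every $j\geq 1$ satisfying (a) or (b).
\end{itemize}
Indeed, for such $j$ the fibres of $\psi_{g,j}$ have measure zero, and $O_{L^\sharp}(h)$ is finite. By \eqref{power}, all $g'\in gV$ outside a null set satisfy $g'^jo\notin O_{L^\sharp}(h)$ for all these $j$. As $\lambda(A^*\cap gV)>0$, we can take $g'\in A^*$. Now choose $M$ so that the finite set $O_{L^\sharp}(g')\cup O_{L^\sharp}(h)$ injects into $X_M$.

\emph{Step 1: descent to a subfield.} Fix $h\in A^*$. Replacing $A$ by a subset, we may assume that all its elements act on $X_K$ as $h$ does. Call two points of $X_K$ equivalent if they lie in the same translates of $O_K(h)$. This relation is $G_\bQ$-invariant, so the quotient is $X_{K_0}$ for a subfield $K_0\subset K$. The set $O_K(h)$ is the full inverse image of $O_{K_0}(h)$, and the translates of $O_{K_0}(h)$ distinguish the points of $X_{K_0}$.

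Let $S_0$ be the set of primes of $K_0$ all of whose extensions to $K$ lie in $S$. If the $D_u$-orbit of $o\in X_K$ is $O_K(h)$, then $u|_K$ is the only prime of $K$ above $u|_{K_0}$. Hence $A\subset C(S_0)$. In Steps 2 and 3 we build a tower of $H$-split abelian extensions over $K_0$, unramified outside $S_0$.

\emph{Step 2: a first separated pair.} Apply $(*)$ to $(K_0,S_0)$ with $m=2$ and $g=h$, and with $H$ enlarged so that it contains $h$. Suppose that $g'^jo\in O_M(h)$. Then (a) fails for $j$, so $g'^jo$ lies above $o\in X_{K_0}$. Since $h\in H$, the orbit $O_M(h)$ injects into $X_{K_0}$. Thus $g'^jo=o$, and $g',h$ are separated in $M$.

\emph{Step 3: lengthening the orbits.} Suppose that $g,h\in A^*$ are separated in $M$, and that $m$ is a prime number with $(m-1)\mid\#O_M(h)$. By $(*)$ and (b), there are $g'\in A^*$ and an extension $M'/M$ in which $g',h$ are separated and $\#O_{M'}(g')=m\cdot\#O_M(g)$. Also $\#O_M(h)$ divides $\#O_{M'}(h)$. The roles of the two elements can be exchanged. Every prime factor $m$ of $k+1$ satisfies $(m-1)\mid k!$. So, by induction on $k$, we obtain a field $M$ and $g,h\in A^*$, separated in $M$, with both orbit lengths divisible by $k!$.

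Finally, take $k\geq\max(N,[L_0:\bQ])$ and put $L=L_0M$. Then $L\subset\Omega$, and $L/L_0$ is $H$-split. If $g^jo\in O_L(h)$, then $g^j$ fixes $M$ pointwise. So $k!\mid j$, and $g^j$ also fixes $L_0$ pointwise. Hence $g,h$ are separated in $L$.
\end{proof}

\section{Grunwald--Wang problems over finite extensions}\label{s:GW}
Throughout this section, $\Omega/K$ is $S$-closed and $\lambda(S)>0$. We let $m$ be a prime number and $H\subset G_\bQ$ a finitely generated subgroup.

\begin{prop}\label{norm}
Let $L_0/K$ be a finite subextension of $\Omega/K$. Then there are number fields $L_0\subset L\subset M\subset\Omega$, with $M/L_0$ $H$-split, such that the following holds. If $b\in M^\times$ is an $m$-th power in $M_v$ for almost all $v\in S(M)$, then $N_{M/L}(b)\in M^{\times m}$.
\end{prop}
\begin{proof}
\emph{Step 1: construction.} Take $L$, $g$, $h$ from Proposition \ref{separate} with $A=C(S)$ and $N=m-1$. Take $L^\sharp\subset\Omega$ from Lemma \ref{supply}. Put $r=m\cdot\#O_L(g)$ and $\psi_j=\psi_{g,j}$. Let $V$ be an open normal subgroup of $G_\bQ$ acting trivially on $X_L$ and on $\mu_m$. The set $C=C(S)\cap gV$ has positive measure. Since translation is continuous in $L^1(G_\bQ)$, there is an open normal subgroup $V_0\subset V$ of $G_\bQ$ with $\lambda(C\setminus Cn^{-1})<2^{-r}\lambda(C)$ for all $n\in V_0$. Hence
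\begin{equation}\label{steinhaus}
\text{for any }\mathcal N\subset V_0\text{ with }\#\mathcal N\leq2^r,\text{ there is }g_0\in C\text{ with }g_0\mathcal N\subset C.
\end{equation}

By Lemma \ref{supply}(b), $\psi_j(V_0)$ is infinite for $0<j<r$. Note that $\psi_1=t_o$. So we can choose $n_1,\ldots,n_{r+1}\in V_0$ such that
\[z_j=\psi_j(n_j)\quad(0<j<r),\qquad z_r=t_o(n_r),\qquad z_{r+1}=t_o(n_{r+1})\]
are linearly independent over $\bF_m$. Let $M/L$ be a finite subextension of $L^\sharp/L$ such that they remain independent in $E=G(M/L)$. We write $[z]\in\bF_m[E]$ for the basis element given by $z\in E$.

\emph{Step 2: a relation between Kummer symbols.} Let $b$ be as in the statement. We claim that if $g'\in C$ and $y\in X_M$ lies above $o\in X_L$, then $g'^r$ fixes every $m$-th root of $y(b)$. Choose $u\in S(\Qbar)$ of large residue characteristic with a Frobenius lift $\phi$ that agrees with $g'$ on the Galois closure of $M(\mu_m,\sqrt[m]{b})/\bQ$. As $y$ is the identity on $K$, we have $y^{-1}u\in S(M)$. So some $m$-th root of $y(b)$ is fixed by $D_u\cap G_{y(M)}$. The element $\phi^r$ lies in this group. It fixes $\mu_m$ because $(m-1)\mid r$. This proves the claim.

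Let $V_1$ be the kernel of the action of $V_0$ on $X_M$, and fix $n\in V_1$. For $y\in X_M$ put
\[x(y)=n\bigl(\sqrt[m]{y(b)}\bigr)\big/\sqrt[m]{y(b)}\in\mu_m.\]
We write $\mu_m$ additively. The element $g'^{-r}(g'n)^r$ is the product of the conjugates $g'^{-i}ng'^i$ for $0\leq i<r$. So the claim gives
\begin{equation}\label{relation}
\sum_{i=0}^{r-1}g^{-i}\,x(g'^iy)=0\qquad\text{if }g',\,g'n\in C\text{ and }y\text{ lies above }o.
\end{equation}

\emph{Step 3: differencing.} For $I\subset\{1,\ldots,r-1\}$ put $n_I=\prod_{j\in I}n_j$, in any fixed order. By \eqref{steinhaus}, there is $g_0\in C$ such that all $g_0n_I$ and all $g_0n_In$ lie in $C$. Define $f_i:E\to\mu_m$ by $f_i(z)=g^{-i}x(g_0^io+z)$, and let $\bF_m[E]$ act on such functions by $([z']f)(z)=f(z+z')$. By \eqref{power}, the relation \eqref{relation} for $g'=g_0n_I$ reads
\[\sum_{i=0}^{r-1}\ \prod_{j\in I}[\psi_i(n_j)]\ f_i=0.\]
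Multiply by $\prod_{0<j<r,\,j\notin I}(-[z_j])$ and sum over $I$. We get
\[\sum_{i=0}^{r-1}\ \prod_{j=1}^{r-1}\bigl([\psi_i(n_j)]-[z_j]\bigr)\ f_i=0.\]
For $i\geq1$, the factor with $j=i$ vanishes. Therefore $\prod_{j=1}^{r-1}(1-[z_j])f_0=0$.

Now $f_0(z)$ is the value at $n$ of the Kummer cocycle of $z(b)$, and $n\in V_1$ was arbitrary. So the class
\[b'=\prod_{j=1}^{r-1}(1-[z_j])\,b\ \in\ M^\times/M^{\times m}=H^1(G_M,\mu_m)\]
restricts to zero on $V_1$. It is therefore represented by a cocycle $c$ on $G_M/V_1$.

\emph{Step 4: two more differences.} The group $\bar V=V_0/V_1$ embeds in a product of copies of $E$ by the maps $t_y$. Thus it is an abelian normal subgroup of $G_L/V_1$, and it acts trivially on $\mu_m$. For $a\in\bar V$ and $\gamma\in G_M/V_1$ we have
\[((a-1)c)(\gamma)=c(a^{-1}\gamma a)-c(\gamma)=c(a^{-1}\gamma a\gamma^{-1}).\]
The right-hand side does not change when $\gamma$ is conjugated by an element of $\bar V$. Hence $(a'-1)(a-1)c=0$ for all $a,a'\in\bar V$. The elements $n_r$ and $n_{r+1}$ restrict to $z_r$ and $z_{r+1}$ on $M$. So $\prod_{j=1}^{r+1}(1-[z_j])$ kills $b$ in $M^\times/M^{\times m}$.

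Extend the $z_j$ to a basis of $E$. The norm element of $\bF_m[E]$ is the product of the elements $([z]-1)^{m-1}$ over this basis. Hence it also kills $b$.
\end{proof}

\begin{theorem}\label{GW}
Let $L/K$ be a finite subextension of $\Omega/K$, $T$ a finite set of primes of $L$, and $\xi_v\in H^1(G_{L_v},\bF_m)$ for $v\in T$. Then there are a finite $H$-split extension $M/L$ in $\Omega$, in which the primes in $T$ split completely, and $\chi\in H^1(G_M,\bF_m)$ with the following properties: $\chi$ is unramified outside $S\cup T$, and its local component at every prime above $v\in T$ is $\xi_v$.
\end{theorem}
\begin{proof}
Enlarge $H$ so that it contains a decomposition group in $G_\bQ$ above each $v\in T$. Take $L\subset L'\subset M$ from Proposition \ref{norm}.

For a finite set $\Sigma\subset S(M)\setminus T(M)$, let $\Sel_\Sigma\subset M^\times/M^{\times m}$ consist of the classes that are locally trivial at $\Sigma$ and have valuation divisible by $m$ at all nonarchimedean primes outside $T$. These groups are finite and decrease as $\Sigma$ grows. Choose $\Sigma$ for which $\Sel_\Sigma$ is minimal. Its elements are then locally trivial at all primes in $S(M)\setminus T(M)$.

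Consider the group of id\`eles
\[Z=\prod_{v'\in T(M)}M_{v'}^\times\times\prod_{v'\notin T(M)\cup\Sigma}U_{v'},\]
where $U_{v'}$ is the unit group ($U_{v'}=M_{v'}^\times$ for archimedean $v'$). By local class field theory, the $\xi_v$ define a character $\xi:Z\to\bF_m$ that is trivial on the second factor.

Let $\mathcal C$ be the id\`ele class group of $M$. An element of $Z$ with trivial image in $\mathcal C/\mathcal C^m$ is the product of an $m$-th power and an element $b\in M^\times$ whose class lies in $\Sel_\Sigma$. The value of $\xi$ on it is
\[\sum_{v\in T}\ \sum_{v'\in\{v\}(M)}\xi_v(b_{v'})=\sum_{v\in T}\ \sum_{v''\in\{v\}(L')}\xi_v\bigl((N_{M/L'}b)_{v''}\bigr).\]
This is zero, because $N_{M/L'}b\in M^{\times m}$ and $T$ splits completely in $M$. Since $Z/Z^m$ is compact, $\xi$ descends to a character of a closed subgroup of the profinite $\bF_m$-vector space $\mathcal C/\mathcal C^m$. Any extension of it to $\mathcal C/\mathcal C^m$ gives the required $\chi$ by class field theory.
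\end{proof}

Note that $\chi$ factors through $G(\Omega/M)$ when $T\subset S(L)$. Assertion (i) below was proved under other hypotheses in \cite{CC}, \cite{Ivanov2} and \cite{Ivanov3}.

\begin{cor}\label{full}
Let $\bv,\bv'\in S(\Omega)$.
\begin{itemize}
\item[(i)] $\Omega_{\bv}$ is algebraically closed. Thus $D_{\bv}\subset G(\Omega/K)$ is the full local Galois group.
\item[(ii)] If $\bv\neq\bv'$, then $D_{\bv}\cap D_{\bv'}=1$.
\end{itemize}
\end{cor}
\begin{proof}
(i) Otherwise the prosolvable group $G_{\Omega_{\bv}}$ has a nonzero character with values in some $\bF_m$. It extends to $G_{L_v}$ for some finite subextension $L$, where $v=\bv|_L$. By Theorem \ref{GW}, this extension is a local component of a character $\chi$ that vanishes on $G_\Omega$. This is a contradiction.

(ii) Otherwise take a nontrivial procyclic subgroup $P$ of the intersection and a nonzero character $\xi:P\to\bF_m$. For a sufficiently large finite subextension $L$ of $\Omega^P/K$, the character $\xi$ extends to $G(\Omega/L)$, and the primes $v=\bv|_L$ and $v'=\bv'|_L$ are distinct. Apply Theorem \ref{GW} with the local component of $\xi$ at $v$, with $0$ at $v'$, and with $H$ containing a lift of a generator of $P$. Then $P\subset G(\Omega/M)$, and $\chi|_P$ equals both $\xi$ and $0$.
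\end{proof}

\section{Local correspondence}\label{s:local}
In this section, we characterize the decomposition groups at the primes in $S^\circ$. From now on, cohomology has coefficients in $\bF_2$ unless others are shown.

Let $\Omega/K$ be $S$-closed and $L/K$ a finite subextension. For a prime $v$ of $L$, let $R_v$ be the quotient of $H^1(G_{L_v})$ by the unramified characters. It is the group of $G_{L_v}$-invariant $\bF_2$-valued characters of the inertia group. We put
\begin{align*}
Q_S(L)&=\Coker\Bigl(H^1(G_L)\to\bigoplus_{v\notin S(L)}R_v\Bigr),\\
\Sha(\Omega/L)&=\Ker\bigl(H^2(G(\Omega/L))\to H^2(G_L)\bigr).
\end{align*}
Recall the Hasse principle for the Brauer group: the map $H^2(G_L)\to\bigoplus_vH^2(G_{L_v})$ is injective.

\begin{lem}\label{sha}
\begin{itemize}
\item[(i)] For any $S$, there is a canonical injection $\Sha(\Omega/L)\to Q_S(L)$.
\item[(ii)] If $\lambda(S)>0$, this map is bijective, and every element of $\Sha(\Omega/L)$ restricts to zero on every finitely generated subgroup $P$ of $G(\Omega/L)$.
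\end{itemize}
\end{lem}
\begin{proof}
Transgression identifies $\Sha(\Omega/L)$ with the cokernel of $H^1(G_L)\to H^1(G_\Omega)^{G_L}$. The inertia groups in $G_L$ at primes outside $S$ lie in $G_\Omega$. Since $\Omega$ is $S$-closed, an element of $H^1(G_\Omega)$ is determined by its restrictions to these groups. This gives an injection
\[\ram:H^1(G_\Omega)^{G_L}\to\bigoplus_{v\notin S(L)}R_v,\]
and (i) follows.

Assume that $\lambda(S)>0$, and take an element $(\xi_v)$ of the direct sum. By Theorem \ref{GW}, there are a finite subextension $M$ of $\Omega^P/L$ and $\chi\in H^1(G_M)$ whose restriction to each inertia group above each $v\notin S$ is given by $\xi_v$. The character $\eta=\chi|_{G_\Omega}$ and its $G_L$-conjugates have the same restrictions to these groups. So $\eta$ is invariant, and $\ram(\eta)=(\xi_v)$. Thus $\ram$ is bijective. Moreover, every $\eta\in H^1(G_\Omega)^{G_L}$ extends to $G_M$ for some such $M$. Its transgression therefore vanishes on $G(\Omega/M)\supset P$.
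\end{proof}

\begin{lem}\label{hasse}
Assume that $\lambda(S)>0$. If $P\subset G(\Omega/K)$ is finitely generated and $H^2(P)\neq0$, then $H^2(P\cap D_{\bv})\neq0$ for some $\bv\in S(\Omega)$.
\end{lem}
\begin{proof}
Put $F=\Omega^P$. A nonzero class in $H^2(P)$ extends to $G(\Omega/L_0)$ for some finite subextension $L_0$ of $F/K$. By Lemma \ref{sha}(ii), its image in $H^2(G_L)$ is nonzero for every finite subextension $L$ of $F/L_0$. The primes of $L$ at which this image is locally nonzero form a nonempty finite set. These sets form a projective system. So the class is nonzero in $H^2(G_{F_v})$ for some prime $v$ of $F$.

Let $\bv$ be a prime of $\Omega$ above $v$. The local class is inflated from $P\cap D_{\bv}$. If $\bv\notin S(\Omega)$, it is inflated through the unramified quotient of $G_{F_v}$, whose $H^2$ vanishes. Hence $\bv\in S(\Omega)$.
\end{proof}

\begin{prop}\label{neukirch}
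Assume that $\lambda(S)>0$. Let $k$ be a $p$-adic field with $p$ odd, and $J$ a $2$-Sylow subgroup of its inertia group. Let $\phi:G_k\to G(\Omega/K)$ be a homomorphism such that $\phi(J)$ is infinite. Then $\phi(G_k)\subset D_{\bv}$ for a unique $\bv\in S(\Omega)$. Moreover, $\bv\in S^\circ(\Omega)$ and $\phi(J)\subset I_{\bv}$.
\end{prop}
\begin{proof}
A $2$-Sylow subgroup of $G_k$ containing $J\simeq\bZ_2$ has the form $J\rtimes\bZ_2$ with a faithful action. Each of its nontrivial normal subgroups meets $J$ in an open subgroup. So $\phi$ maps it isomorphically onto a $2$-Sylow subgroup $P$ of $\Gamma=\phi(G_k)$. The pro-$2$ group $P$ is not free, so $H^2(P)\neq0$. Its subgroups of infinite index are trivial or isomorphic to $\bZ_2$. By Lemma \ref{hasse}, $P\cap D_{\bv}$ is therefore open in $P$ for some $\bv\in S(\Omega)$.

Let $\Gamma_0$ be a sufficiently small open normal subgroup of $\Gamma$. Then $P_0=P\cap\Gamma_0$ is a nontrivial subgroup of $D_{\bv}$, so its normalizer fixes $\bv$ by Corollary \ref{full}(ii). As $P_0$ is a Sylow subgroup of $\Gamma_0$, the Frattini argument gives $\Gamma=\Gamma_0N_\Gamma(P_0)$. Hence $\Gamma\cap D_{\bv}$ is dense in $\Gamma$, that is, $\Gamma\subset D_{\bv}$. Uniqueness follows from Corollary \ref{full}(ii).

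The prime $\bv$ is nonarchimedean because $P$ is infinite. Suppose that $\bv\mid2$. By Corollary \ref{full}(i), $P=G_\kappa$ for an algebraic extension $\kappa/\bQ_2$. Extensions of even degree kill $H^2$ of a $2$-adic field. So $\kappa$ is a union of extensions of odd degree of some $2$-adic field $\kappa_0$. Then $H^1(G_{\kappa_0})$, of dimension at least $3$, injects into $H^1(P)$, of dimension at most $2$. This is impossible.

Finally, an open subgroup of $J$ lies in the commutator subgroup of $G_k$, and $D_{\bv}/I_{\bv}\simeq\widehat\bZ$ is abelian and torsion free. So $\phi(J)\subset I_{\bv}$.
\end{proof}

\begin{theorem}\label{loccor}
For $i=1,2$, let $\Omega_i/K_i$ be $S_i$-closed with $\lambda(S_i)>0$. Let $\sigma:G(\Omega_1/K_1)\isom G(\Omega_2/K_2)$ be an isomorphism. Then there is a unique bijection $\sigma_*:S_1^\circ(\Omega_1)\to S_2^\circ(\Omega_2)$ with $\sigma(D_{\bv})=D_{\sigma_*\bv}$. It is Galois-equivariant and preserves residue characteristics. A quadratic character of an open subgroup is ramified at $\bv$ if and only if the corresponding character is ramified at $\sigma_*\bv$.
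\end{theorem}
\begin{proof}
By Corollary \ref{full}(i) and Proposition \ref{neukirch}, we have $\sigma(D_{\bv})\subset D_{\bw}$ and $\sigma^{-1}(D_{\bw})\subset D_{\bv'}$ for unique $\bw\in S_2^\circ(\Omega_2)$ and $\bv'\in S_1^\circ(\Omega_1)$. Corollary \ref{full}(ii) gives $\bv'=\bv$, so $\sigma(D_{\bv})=D_{\bw}$. Bijectivity follows by symmetry, and equivariance by uniqueness. The residue characteristic of $\bv$ is the only $p$ such that $D_{\bv}$ surjects onto $\bZ_p^2$. In odd residue characteristic, the unramified local characters with values in $\bF_2$ are exactly those that lift to $\bZ_2$.
\end{proof}

\section{Recovering the residue characteristics}\label{s:oneside}
In this section, we show that our hypothesis passes from one set to the other. Nothing is known in advance about the decomposition groups of the second set. We therefore compare the two sides by means of an index, in which the class groups cancel.

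Let $\Omega/K$ be $S$-closed, with $S$ arbitrary. For a finite subextension $L/K$, let
\[\rho_L:H^1(G(\Omega/L))\to\bF_2[S^\circ(L)]\]
send a character to the formal sum of the primes in $S^\circ(L)$ at which it ramifies.

Suppose that $L$ is the fixed field of the kernel of a character $\theta:G(\Omega/M)\to\overline\bF_2^\times$, where $M/K$ is a finite subextension. Then $\Theta=G(L/M)$ is cyclic of odd order. For an $\bF_2[\Theta]$-module $Y$, let $d(Y)$ be the dimension of the $\theta$-eigenspace of $Y\otimes\overline\bF_2$. This is additive in exact sequences. For a finite $\Theta$-set $T$, the number $d(\bF_2[T])$ is the number of free orbits. If a $\Theta$-homomorphism $f$ has finite kernel and cokernel, we put
\[\ind f=d(\Coker f)-d(\Ker f).\]
The index is additive under composition.

\begin{lem}\label{index}
The groups $\Ker\rho_L$, $\Coker\rho_L$ and $Q_S(L)$ are finite, and
\[|\ind\rho_L+d(Q_S(L))|\leq4[M:\bQ].\]
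\end{lem}
\begin{proof}
Put $n=[M:\bQ]$. Consider the valuation map from $H^1(G_L)=L^\times/L^{\times2}$ to the $\bF_2$-vector space on the nonarchimedean primes of $L$. Its cokernel is $\Cl_L/2$, and its kernel is an extension of $\Cl_L[2]$ by $\mathcal O_L^\times/\mathcal O_L^{\times2}$. We have $d(\Cl_L/2)=d(\Cl_L[2])$. By Dirichlet's unit theorem, and because $\#\Theta$ is odd, $\mathcal O_L^\times/\mathcal O_L^{\times2}$ is isomorphic to the permutation module on the archimedean primes. So the index of the valuation map lies in $[-n,0]$.

Omitting the primes above $2$ gives a map of index in $[-2n,0]$. At the remaining primes, the valuation modulo $2$ is the map to $R_v=\bF_2$. Now add the summands $R_v$ for the primes $v\notin S(L)$ above $2$ and $\infty$. We obtain
\[\rho^+:H^1(G_L)\to\bF_2[S^\circ(L)]\oplus\bigoplus_{v\notin S(L)}R_v.\]
This last step raises the index by at most
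\[\sum_{v\mid2\infty}\dim H^1(G_{M_v},\overline\bF_2(\theta^{-1}))\leq\sum_{v\mid2}([M_v:\bQ_2]+2)+n\leq4n.\]
Here $v$ runs over primes of $M$, and we used the local Euler characteristic formula. Thus $\rho^+$ has finite kernel and cokernel, and $|\ind\rho^+|\leq4n$.

Finally, $H^1(G(\Omega/L))$ consists of the characters unramified outside $S$. Hence $\Ker\rho^+=\Ker\rho_L$, and the sequence $0\to\Coker\rho_L\to\Coker\rho^+\to Q_S(L)\to0$ is exact.
\end{proof}

\begin{theorem}\label{oneside}
Let $\Omega/K$ be $S$-closed with $\lambda(S)>0$, and let $\Omega'/K'$ be $S'$-closed with $S'$ arbitrary. If $G(\Omega/K)\simeq G(\Omega'/K')$, then $\ch(S)\setminus\ch(S')$ is finite. In particular, $\lambda(S')>0$.
\end{theorem}
\begin{proof}
Identify both groups with $G$. For a subextension $L$ of $\Omega/K$, write $L'$ for the corresponding subextension of $\Omega'/K'$. By Corollary \ref{full}(i), we may pass to an open subgroup and assume that $S$ contains no real prime. Then $G$ has no element of order $2$, by Lemma \ref{hasse}.

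\emph{Step 1: a partial map between primes.} Let $W\subset S'^\circ$ be the set of primes whose inertia groups in $G$ have nontrivial $2$-Sylow subgroups. These Sylow subgroups are infinite. So Proposition \ref{neukirch} gives a $G$-equivariant map $\pi:W(\Omega')\to S^\circ(\Omega)$ with $D_{\bw}\subset D_{\pi\bw}$. For each open subgroup $U=G(\Omega/L)$, it induces a map $\pi:W(L')\to S^\circ(L)$.

If $w\in S'^\circ(L')\setminus W(L')$, the $w$-component of $\rho_{L'}$ is zero. Let $w\in W(L')$, and let $\bw$ lie above $w$. By Proposition \ref{neukirch}, a $2$-Sylow subgroup of $I_{\bw}\cap U$ lies in a $2$-Sylow subgroup of $I_{\pi\bw}\cap U$, and the latter is isomorphic to $\bZ_2$. Put $c_w=1$ if the two are equal, and $c_w=0$ otherwise. Then the $w$-component of $\rho_{L'}$ is $c_w$ times the $\pi(w)$-component of $\rho_L$.

Since $\Coker\rho_{L'}$ is finite, it follows that the fibres of $\pi:W(L')\to S^\circ(L)$ are finite. So we can define
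\[\beta_L:\bF_2[S^\circ(L)]\to\bF_2[S'^\circ(L')],\qquad v\mapsto\sum_{\pi(w)=v}c_w\,w,\]
and we have $\rho_{L'}=\beta_L\circ\rho_L$. By Lemma \ref{index}, $\beta_L$ has finite kernel and cokernel. In particular, $T_0=S^\circ\setminus\pi(W)$ is a finite set of primes of $K$.

Let $v_1,\ldots,v_k\in S^\circ\setminus T_0$ be distinct primes whose residue characteristics $p_1,\ldots,p_k$ do not lie in $\ch(S')$. It suffices to bound $k$.

\emph{Step 2: choice of $\theta$.} Choose $\bw_i\in W(\Omega')$ such that $\bv_i=\pi\bw_i$ lies above $v_i$. By Corollary \ref{full}(i), there is a surjection $D_{\bv_i}\to\bZ_{p_i}^2$. The image of $D_{\bw_i}$ is procyclic, because $\bw_i\nmid p_i$. So there is a character $\theta_i:D_{\bv_i}\to\overline\bF_2^\times$ of order $p_i$ that is trivial on $D_{\bw_i}$.

For each $i$, apply Theorem \ref{GW} over $K$ with $m=p_i$, prescribing $\theta_i$ at $v_i$ and the trivial character at the other $v_j$. Let $M$ be the compositum of the resulting fields, and $\theta:G(\Omega/M)\to\overline\bF_2^\times$ the product of the resulting characters. Every $v_i$ splits completely in $M$. For every $\gamma\in G$, the character $\theta$ is nontrivial on $D_{\gamma\bv_i}$ and trivial on $D_{\gamma\bw_i}$. Define $L$, $\Theta$ and $d$ from $\theta$ as above.

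\emph{Step 3: a lower bound for $\ind\beta_L$.} The map $\beta_L$ is the direct sum of a map with source $0$ and of the maps
\[\beta_v:\bF_2[\{v\}(L)]\to\bF_2[\pi^{-1}(\{v\}(L))]\qquad(v\in S^\circ(M)),\]
almost all of which are bijective. The set $\{v\}(L)$ is a single $\Theta$-orbit, so $\ind\beta_v\geq-1$. If $v$ is not above $T_0$, then $\pi^{-1}(\{v\}(L))$ is nonempty. An orbit that maps onto a free orbit is free, so $\ind\beta_v\geq0$ in this case. If $v$ lies above some $v_i$, then by Step 2 the orbit $\{v\}(L)$ is not free, while its inverse image contains a free orbit. So $\ind\beta_v\geq1$ in this case. Altogether,
\[\ind\beta_L\geq(k-\#T_0)[M:K].\]

\emph{Step 4: an upper bound for $\ind\beta_L$.} The decomposition groups of $\Omega'/L'$ are finitely generated. By Lemma \ref{sha}(ii), every class in $\Sha(\Omega/L)$ vanishes on all of them. By the Hasse principle for $L'$, it lies in $\Sha(\Omega'/L')$. Lemma \ref{sha} thus gives $\Theta$-equivariant maps
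\[Q_S(L)\simeq\Sha(\Omega/L)\subset\Sha(\Omega'/L')\hookrightarrow Q_{S'}(L').\]
So $d(Q_S(L))\leq d(Q_{S'}(L'))$. Applying Lemma \ref{index} on both sides, we get
\[\ind\beta_L=\ind\rho_{L'}-\ind\rho_L\leq4([K:\bQ]+[K':\bQ])[M:K].\]
Therefore $k\leq\#T_0+4([K:\bQ]+[K':\bQ])$.
\end{proof}

\section{Construction of an isomorphism of fields}\label{s:fields}
In this section, we keep the assumptions of Theorem \ref{loccor}, and we use $\sigma$ to identify the two Galois groups with one group $G$. For an open subgroup $U\subset G$ with fixed fields $L_i\subset\Omega_i$, we put
\[X_U=X_{L_1}\sqcup X_{L_2}.\]
The symbol $o\in X_U$ refers to the point of $X_{L_1}$. The fixed fields of $U'$ are denoted by $L'_i$.

The map $\sigma_*$ induces a bijection $S_1^\circ(L_1)\to S_2^\circ(L_2)$. For $\p\in S_1^\circ(L_1)$ and a prime $u$ of $\Qbar$ of the same residue characteristic, put
\[B(u,\p)=\{y\in X_{L_1}\mid y^{-1}u=\p\}\sqcup\{y\in X_{L_2}\mid y^{-1}u=\sigma_*\p\}.\]
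Since $\sigma_*$ preserves residue characteristics, each of the two parts is a $D_u$-orbit.

\begin{definition}
For $B\subset X_U$, let $C(B)$ be the closed set of $g\in G_\bQ$ with the following property: every neighbourhood of $g$ contains Frobenius lifts at primes $u$ of arbitrarily large residue characteristic such that $B=B(u,\p)$ for some $\p$. We call $B$ a \emph{line} if $C(B)\neq\emptyset$, and a \emph{heavy line} if $\lambda(C(B))>0$.
\end{definition}

We will use the following properties.
\begin{itemize}
\item[(L1)] If $g\in C(B)$, then $B$ consists of one $g$-orbit in $X_{L_1}$ and one in $X_{L_2}$.
\item[(L2)] If $B$ is a line, $\gamma\in G_\bQ$, and $\delta\in G$ normalizes $U$, then $\gamma\circ B\circ\delta$ is a line.
\item[(L3)] Every $g\in C(S_1)$ lies in $C(B)$ for some line $B\subset X_U$ containing $o$.
\item[(L4)] Let $U'\subset U$ be open, let $g\in C(B)$, and let $y\in X_{L'_1}$ lie above a point of $B$. Then $g\in C(B')$ for some line $B'\subset X_{U'}$ that contains $y$ and maps onto $B$.
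\end{itemize}
Indeed, (L1) holds because $I_u$ acts trivially on $X_U$ when the residue characteristic is large. (L2) follows from $\gamma\circ B(u,\p)\circ\delta=B(\gamma u,\delta^{-1}\p)$. For (L3) and (L4), use the sets $B(u,u|_{L_1})$ and $B(u,y^{-1}u)$, which take only finitely many values.

\begin{lem}\label{swap}
Let $B\subset X_U$ be a line, $H\subset G_\bQ$ a finitely generated subgroup, and $V\subset G_\bQ$ an open subgroup acting trivially on $X_U$. Then there are a subgroup $U'\subset U$ of index $2$, with both $L'_i/L_i$ $H$-split, and an element $n\in V$ that acts on the double cover $X_{U'}\to X_U$ as follows: it exchanges the two points above each point of $B$, and fixes all other points.
\end{lem}
\begin{proof}
Choose infinitely many pairs $(u_s,\p_s)$ with distinct residue characteristics $p_s$, such that $B=B(u_s,\p_s)$ and $I_{u_s}\subset V$. Being $H$-split on both sides is a condition of finite codimension on $H^1(U)$. By Lemma \ref{characters}, some $\chi\in H^1(U)$ satisfying this condition is unramified over $L_1$ outside $\{\p_s\}_s$ and ramified at one of these primes, say $\p_s$. Put $U'=\Ker\chi$.

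Among the primes of $L_1$ above $p_s$, only $\p_s$ ramifies in $L'_1$. By Theorem \ref{loccor}, among the primes of $L_2$ above $p_s$, exactly $\sigma_*\p_s$ ramifies in $L'_2$. So we can take any $n\in I_{u_s}$ that generates the maximal pro-$2$ quotient of $I_{u_s}$.
\end{proof}

\begin{prop}\label{parity}
Let $B_0\subset X_U$ be a heavy line, and let $B_1,\ldots,B_k\subset X_U$ be lines, with $k\geq1$. Then $\#(B_0\cap B_1\cap\cdots\cap B_k)$ is even.
\end{prop}
\begin{proof}
We use induction on $k$, for all $U$ at once.

Let $k=1$. The subgroup $\Gamma\subset G_\bQ$ generated by $C(B_0)$ stabilizes $B_0$. It has positive measure, so it is open. Apply Lemma \ref{swap} to $B_1$ with $H=1$ and some $V\subset\Gamma$. Let $\widetilde B_0\subset X_{U'}$ be the inverse image of $B_0$.

An element $g\in C(B_0)$ acts on $X_{U'}$ as a Frobenius lift at a prime $u$ such that $I_u$ acts trivially and $B_0=B(u,\p)$ for some $\p$. Its cycles on $\widetilde B_0$ correspond to the primes of $L'_1$ above $\p$ together with the primes of $L'_2$ above $\sigma_*\p$. These two sets are in bijection under $\sigma_*$. So $g$ has an even number of cycles on a set of even cardinality, and it acts as an even permutation. Hence every element of $\Gamma$ acts on $\widetilde B_0$ as an even permutation. This applies to $n$, which acts as a product of $\#(B_0\cap B_1)$ transpositions.

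Let $k\geq2$. Choose $g_0\in C(B_0)^*$ and $g_j\in C(B_j)$ for $0<j<k$. Apply Lemma \ref{swap} to $B_k$, with $H$ generated by $g_0,\ldots,g_{k-1}$. Then every $g_j$-orbit in $X_{U'}$ injects into $X_U$. By (L1) and (L4), for $0<j<k$ there is a line $B'_j\subset X_{U'}$ mapping bijectively onto $B_j$. By (L2), its image $B''_j$ under the nontrivial element of $U/U'$ is a line, and so is $nB'_1$.

The elements of $C(B_0)$ that act on $X_{U'}$ as $g_0$ does form a set of positive measure. By (L4), this set is covered by the sets $C(B')$, where $B'$ runs over the finitely many lines mapping bijectively onto $B_0$. So one of these lines, say $B'_0$, is heavy.

Consider the $\bF_2$-valued function
\[f=1_{B'_0}\cdot(1_{B'_1}+1_{nB'_1})\cdot\prod_{j=2}^{k-1}(1_{B'_j}+1_{B''_j})\]
on $X_{U'}$. It is a sum of indicator functions of intersections of $B'_0$ with $k-1$ lines. So the sum of its values is $0$ by induction. On the other hand, $1_{B'_1}+1_{nB'_1}$ is the pullback of $1_{B_1\cap B_k}$, and $1_{B'_j}+1_{B''_j}$ is the pullback of $1_{B_j}$. So the sum of the values of $f$ is $\#(B_0\cap\cdots\cap B_k)$ modulo $2$.
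\end{proof}

Let $Y_U$ be the set of $y\in X_{\Omega_2}$ such that $y|_{L_2}$ lies on every line of $X_U$ through $o$. This set is closed. By (L4), we have $Y_{U'}\subset Y_U$ for $U'\subset U$.

\begin{prop}\label{point}
The set $Y=\bigcap_UY_U$ has exactly one element.
\end{prop}
\begin{proof}
By Proposition \ref{separate}, there are arbitrarily small $U$ for which some $g,h\in C(S_1)^*$ are separated in $L_1$. Fix such a $U$. The elements of $C(S_1)$ that act on $X_U$ as $g$ does form a set of positive measure. By (L3) and (L1), there is therefore a heavy line meeting $X_{L_1}$ in $O_{L_1}(g)$. Likewise there is a line meeting $X_{L_1}$ in $O_{L_1}(h)$. So the intersection of all lines through $o$ meets $X_{L_1}$ in $\{o\}$. Its cardinality is even by Proposition \ref{parity}, so it also meets $X_{L_2}$. Thus $Y_U\neq\emptyset$, and $Y\neq\emptyset$ by compactness.

Let $y,y'\in Y$. After transporting $(K_2,S_2,\Omega_2)$ along $y$, we may assume that $y$ is the inclusion. Let $g\in C(S_1)$, and let $U$ be arbitrary. By (L3), there is a line $B$ through $o$ with $g\in C(B)$. It contains $y|_{L_2}$ and $y'|_{L_2}$. Hence $y'|_{L_2}\in O_{L_2}(g)$. Moreover, $B=B(u,\p)$ implies $u|_{L_2}=\sigma_*\p\in S_2(L_2)$, so $g\in C(S_2)$.

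Thus $C(S_1)\subset C(S_2)$, and we can apply Proposition \ref{separate} to $\Omega_2/K_2$ with $A=C(S_1)$. It gives arbitrarily large $L_2$ in which two elements of $C(S_1)$ are separated. For each of these fields, $y'|_{L_2}$ is the inclusion. So $y'=y$.
\end{proof}

\section{Main results}\label{s:main}
We now combine the preceding sections.

\begin{theorem}\label{main}
For $i=1,2$, let $S_i$ be a set of primes of a number field $K_i$, and $\Omega_i/K_i$ an $S_i$-closed extension. Assume that $\lambda(S_i)>0$ for at least one $i$. Let $\sigma:G(\Omega_1/K_1)\isom G(\Omega_2/K_2)$ be an isomorphism. Then there is a unique isomorphism $\tau:\Omega_2\isom\Omega_1$ such that $\tau(K_2)=K_1$ and
\[\sigma(\delta)=\tau^{-1}\circ\delta\circ\tau\qquad\text{for all }\delta\in G(\Omega_1/K_1).\]
It carries the noncomplex primes in $S_2$ onto the noncomplex primes in $S_1$.
\end{theorem}
\begin{proof}
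By Theorem \ref{oneside}, both sets have positive Frobenius measure. So \S\ref{s:fields} applies. Let $\tau:\Omega_2\to\Qbar$ be the element of $Y$.

Let $\gamma\in G_{K_1}$, and let $\delta$ be its image in $G$. For every open normal subgroup $U$, the map $y\mapsto\gamma\circ y\circ\delta^{-1}$ on $X_U$ fixes $o$, and it permutes the lines by (L2). So the corresponding map on $X_{\Omega_2}$ preserves $Y$. By Proposition \ref{point},
\[\gamma\circ\tau=\tau\circ\sigma(\gamma|_{\Omega_1})\qquad(\gamma\in G_{K_1}).\]
This formula shows that $\tau(\Omega_2)\subset\Omega_1$ and $\tau(K_2)\subset K_1$. By symmetry, $K_1$ also embeds in $K_2$, so $\tau(K_2)=K_1$. If $\gamma$ fixes $\tau(\Omega_2)$ pointwise, then $\sigma(\gamma|_{\Omega_1})=1$, so $\gamma$ fixes $\Omega_1$. Hence $\tau(\Omega_2)=\Omega_1$. This proves existence.

Now let $\tau'$ be any isomorphism with $\tau'(K_2)=K_1$ that induces $\sigma$. By Corollary \ref{full}(i), the noncomplex primes in $S_i$ are exactly the primes that ramify in $\Omega_i$. So $\tau'$ matches them. For $\bv\in S_1^\circ(\Omega_1)$, the prime $\tau'^{-1}\bv$ has decomposition group $\sigma(D_{\bv})$, and so it equals $\sigma_*\bv$. Hence every set $B(u,\p)$ that contains $o$ also contains $\tau'|_{L_2}$. Thus $\tau'\in Y$, and $\tau'=\tau$.
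\end{proof}

\begin{cor}\label{maindensity}
Assume that $\dsup(\ch(S_i))>0$ for at least one $i$; this holds if $\dsup(S_i)>0$. Then every isomorphism $G_{K_1,S_1}\isom G_{K_2,S_2}$ is induced by a unique isomorphism $\tau:K_{2,S_2}\isom K_{1,S_1}$ with $\tau(K_2)=K_1$. The same holds for the maximal prosolvable quotients and the corresponding fields.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{density}.
\end{proof}

\begin{cor}
\begin{itemize}
\item[(i)] Assume that $\lambda(S_i)>0$ for at least one $i$. Then every open injective homomorphism $G_{K_1,S_1}\to G_{K_2,S_2}$ is induced by a unique isomorphism $\tau:K_{2,S_2}\isom K_{1,S_1}$ with $\tau(K_2)\subset K_1$.
\item[(ii)] If $\lambda(S)>0$, then $\Out(G_{K,S})$ is canonically isomorphic to the group of automorphisms of $K$ that preserve the set of noncomplex primes in $S$.
\end{itemize}
\end{cor}
\begin{proof}
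For (i), apply Theorem \ref{main} with $K_2$ replaced by the fixed field of the image. This does not change $\lambda(S_2)$. For (ii), Theorem \ref{main} identifies $\Aut(G_{K,S})$ with the group of automorphisms of $K_S$ that preserve $K$. The inner automorphisms correspond to $G_{K,S}$. By the last assertion of the theorem and the maximality of $K_S$, an automorphism of $K$ extends to $K_S$ exactly when it preserves the noncomplex primes in $S$.
\end{proof}

\begin{rem}
Here are three kinds of sets to which Theorem \ref{main} applies.
\begin{itemize}
\item[(a)] Let $K\neq\bQ$, and let $S$ consist of one prime above each prime number that splits completely in $K$. Then no prime number is invertible in the ring of $S$-integers.
\item[(b)] Let $S$ be the set of inert primes of a quadratic field. Then $S$ has Dirichlet density $0$, while $\lambda(S)=1/2$.
\item[(c)] Enumerate the cosets of the open normal subgroups of $G_\bQ$. For the $n$-th coset, choose a prime number $p_n>p_{n-1}$ having a Frobenius lift in it. Any $S$ with $\ch(S)=\{p_1,p_2,\ldots\}$ satisfies $\lambda(S)=1$. The sequence $p_n$ can be made to grow as fast as one likes.
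\end{itemize}
\end{rem}

\begin{rem}
Some hypothesis on the sets is necessary, since $G_{\bQ,\emptyset}$ and $G_{\bQ(\sqrt{-1}),\emptyset}$ are both trivial. Our method gives nothing when both sets have Frobenius measure zero. In particular, we do not treat finite sets, and we do not know whether Theorem \ref{main} holds for all infinite sets.
\end{rem}

\end{document}
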